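\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{center}
{\Large\bf Rational curves on hyperk\"ahler varieties\\[2mm]
over finite fields\\[2mm]
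and twists of Lagrangian fibrations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Bogomolov and Tschinkel conjectured that every point of a simply connected
smooth projective variety over $\overline\F_p$ with trivial canonical bundle
lies on a rational curve. Let $X$ be a projective hyperk\"ahler manifold of any
deformation type with $b_2\geq5$. Suppose that $X$ has a Lagrangian fibration
over $\PP^n$, and that some smooth fiber is not isogenous to a product of
elliptic curves. We prove the conjecture for almost all reductions of $X$.
Along the way we show that every projective hyperk\"ahler manifold with
$b_2\geq 5$ and a Lagrangian fibration over $\PP^n$ is rationally dominated by
one with two transversal Lagrangian fibrations.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Rational curves through algebraic points}

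Over an uncountable algebraically closed field, a projective variety with a
rational curve through each point is uniruled. The field $\overline\F_p$ is
countable, and the points of a variety over it can be exhausted by rational
curves of unbounded degree. Bogomolov and Tschinkel discovered that this happens
on Kummer surfaces, including those which are not uniruled (\cite{BT1}). In the
same paper they proposed the following.

\begin{conjecture}\label{conj}
Let $X$ be a smooth projective variety over $\overline\F_p$, of positive
dimension, with trivial canonical bundle and trivial fundamental group. Then
every point of $X(\overline\F_p)$ lies on a rational curve.
\end{conjecture}

Their theorem comes from a property of abelian varieties over $\overline\F_p$:
each point of a Jacobian is a multiple of a point of the curve
(\cite{BT1,BT2}). Poonen extended this property to generating subvarieties of
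semiabelian varieties (\cite{Po}). In \cite{BT1} it is applied to certain
quotients of abelian varieties by finite groups. Here we apply it to the fibers
of a Lagrangian fibration and to their limits.

\subsection{Hyperk\"ahler manifolds with Lagrangian fibrations}

A {\bf hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold
whose space of holomorphic 2-forms is spanned by a symplectic form. A
{\bf Lagrangian fibration} on it is a surjective morphism with connected
Lagrangian fibers onto a normal projective variety. Its smooth fibers are
abelian varieties. The main result of this paper is as follows.

\begin{theorem}\label{main}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\geq5$, and
$\pi\colon X\to\PP^n$ a Lagrangian fibration. Assume that
\begin{itemize}
\item[$(*)$] some smooth fiber of $\pi$ is not isogenous to a product of
elliptic curves.
\end{itemize}
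Let $\cX$ be a smooth projective model of $X$ over a finitely generated ring
$R\subset\C$. Then there is a dense open set $S\subset\Spec R$ such that, for
every prime $p$ and every $s\in S(\overline\F_p)$, each point of
$\cX_s(\overline\F_p)$ lies on a rational curve.
\end{theorem}

\begin{proof} Subsection \ref{ss:proof}. \end{proof}

When $X$ is defined over a number field, this is Conjecture \ref{conj} for all
but finitely many of its reductions. The fibration need not have a section, and
the points of the singular fibers are included. In a family of such manifolds,
one finite set of primes serves for all members (Corollary \ref{families}).
Condition $(*)$ holds for the Beauville--Mukai and Debarre systems of very ample
curves, and for the intermediate Jacobian fibration of every smooth cubic
fourfold (Subsection \ref{ss:examples}).

We do not prove Conjecture \ref{conj} in full. The argument needs a fibration,
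and $(*)$ excludes K3 surfaces.

The proof goes as follows. Suppose that a uniruled divisor dominates the base.
Its images under fiberwise multiplication contain all $\overline\F_p$-points of
a general fiber. This says nothing about the special fibers, because the curves
obtained have unbounded degree and one cannot pass to a limit. To reach them we
use a second fibration: the closure of the set of points lying on no rational
curve turns out to be swept out by fiber components of both fibrations, and
this forces it to be empty.

A second fibration need not exist on $X$, so we produce one on a twist. Two
fibrations $\pi_i\colon Y\to B_i$ are called {\bf transversal} if the morphism
$(\pi_1,\pi_2)\colon Y\to B_1\times B_2$ is finite.

\begin{theorem}\label{double}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\geq5$, and
$\pi\colon X\to\PP^n$ a Lagrangian fibration. Then there exist a projective
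hyperk\"ahler manifold $Y$ of the same dimension, a dominant rational map
$Y\dto X$, and transversal Lagrangian fibrations $\pi_1,\pi_2$ on $Y$, such that
$\pi_1$ has the same base and the same general fibers as $\pi$.
\end{theorem}

\begin{proof} Subsection \ref{ss:double}. \end{proof}

The manifold $Y$ is birational to a degenerate twistor deformation of $X$
(\cite{Ve,BDV}). To obtain $\pi_2$ from a nef isotropic class we use the
hyperk\"ahler SYZ conjecture, proved for all deformation types in the recent
preprint \cite{OAI}.

Several of these ideas have precedents. Rational curves were transported from
the Tate--Shafarevich twists of an elliptic K3 surface to the surface itself in
\cite{BT0}, and recently in \cite{Zou}. Pairs of Lagrangian fibrations were used
in \cite{KLV} to prove the vanishing of the Kobayashi pseudometric. Twists with
two fibrations appear, for particular deformation types, in \cite{HS,Bai}.

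\section{Abelian fibrations over finite fields}

In this section $k=\overline\F_p$, unless stated otherwise, and points are
closed points.

\subsection{Rational curves and rational maps}

\begin{definition}
A point of a projective variety is {\bf covered} if it lies in the image of a
non-constant morphism from $\PP^1$, and {\bf uncovered} otherwise.
\end{definition}

Rational curves specialize to connected unions of rational curves. Hence every
point of a uniruled projective variety is covered. By the graph of a rational
map we always mean the closed graph.

\begin{proposition}\label{abh}
Let $k$ be any algebraically closed field, $W$ a regular integral scheme
projective over $k$ or over $k[[t]]$, and $\phi\colon W\dto X$ a rational map to
a projective $k$-variety. Let $\Gamma$ be the normalization of its graph, and
$E\subset\Gamma$ the exceptional locus of $\Gamma\to W$. Then $E$ is a union of
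ruled divisors, and each closed point of $E$ lies on a rational curve in $E$
which is not contracted in $X$. In particular, if $(w,x)$ is a point of the
graph and $\phi$ is not defined at $w$, then $x$ is covered.
\end{proposition}

\begin{proof}
Since $W$ is regular, $E$ has pure codimension one, and by Abhyankar's theorem
each of its components is ruled over its image in $W$
(\cite[VI.1.2 and VI.1.5]{Ko}). By specialization, each closed point of $E$ lies
on a rational curve contracted in $W$. This curve is not contracted in $X$,
because $\Gamma\to W\times X$ is finite. If $\phi$ is not defined at $w$, then
the whole fiber of $\Gamma$ over $w$ lies in $E$, by Zariski's main theorem.
\end{proof}

\begin{lemma}\label{transport}
Let $\phi\colon Y\dto X$ be a generically \'etale rational map of smooth
projective varieties with trivial canonical bundles, over any algebraically
closed field. Then $\phi$ is \'etale wherever it is defined. If $(y,x)$ is a
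point of its graph and $y$ is covered, then $x$ is covered.
\end{lemma}

\begin{proof}
The pullback of a volume form is non-zero and regular in codimension one. It is
therefore a volume form on $Y$, which gives the first assertion. If $\phi$ is
defined at $y$, then it does not contract a rational curve through $y$. If it is
not, apply Proposition \ref{abh}.
\end{proof}

\subsection{Multiples of points}

An irreducible locally closed subset of an abelian variety is {\bf generating}
if it is not contained in a translate of a proper abelian subvariety. The next
lemma is due to Bogomolov--Tschinkel and Poonen (\cite{BT2,Po}). We include a
proof of the form we need.

\begin{lemma}\label{multiples}
Let $A\neq0$ be an abelian variety over $k$, $U\subset A$ a generating subset,
$x\in A(k)$, and $N$ a positive integer. Then $x=my$ for some $y\in U(k)$ and
some positive integer $m\equiv1\pmod N$.
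\end{lemma}

\begin{proof}
Take an irreducible complete intersection curve of ample divisors in
$\overline U$ which meets $U$. A morphism from $\overline U$ to a projective
variety which contracts this curve is constant, so the curve is generating. Let
$j\colon C\to A$ be its normalization. Then $j_*\colon\operatorname{Jac}C\to A$
is surjective. Fix $c_0\in C(k)$ and $\xi\in\operatorname{Jac}C(k)$ with
$j_*\xi=x-j(c_0)$. Choose a finite field $\F_q$ over which all these data are
defined, together with each point of the finite set $C\setminus j^{-1}(U)$. Let
$F$ be its Frobenius.

Let $P$ be the set of primes dividing $N\ord(x)$, and $A_P$ the $P$-primary part
of the torsion group $A(k)$. The automorphism group of $A_P$ is a finite product
of groups $GL_a(\Z_\ell)$, so its profinite order involves only finitely many
primes. Hence, for every large prime $r$, an element of $A_P$ fixed by $F^r$ is
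fixed by $F$.

For large $r$, each divisor class of degree $r$ on $C$ over $\F_q$ contains a
prime divisor, by the Chebotarev theorem for function fields. Apply this to the
class $r(c_0+\xi)$, where $r\notin P$ is a large prime. Let $c$ be a geometric
point of the resulting prime divisor, and put $y=j(c)$. Then
$y\in U(\F_{q^r})$, and
\[
y+Fy+\dots+F^{r-1}y=rx.
\]
The $P$-primary component $y_P$ of $y$ is fixed by $F$. Therefore $ry_P=rx$, and
$y_P=x$. Thus $y-x$ has order prime to $N\ord(x)$. It remains to take $m$
divisible by this order and congruent to $1$ modulo $N\ord(x)$.
\end{proof}

\subsection{The closure of the uncovered points}

\begin{definition}
An {\bf abelian fibration} is a surjective morphism $\pi\colon Y\to B$ of
projective varieties which is a torsor under an abelian scheme of positive
relative dimension over a dense open set $B^\circ\subset B$.
\end{definition}

The following construction works over any algebraically closed field. After
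shrinking $B^\circ$, choose a finite \'etale multisection of degree $d$ over it.
Write $z_1,\dots,z_d$ for its points on a geometric fiber. For
$m\equiv1\pmod d$, the formula
\begin{equation}\label{mult}
[m](y)=y+\frac{m-1}{d}\sum_{i=1}^d(y-z_i)
\end{equation}
defines a rational map $[m]\colon Y\dto Y$ over $B$, regular over $B^\circ$.
Choose on a geometric fiber an origin $o$ with $\sum(o-z_i)=0$; we call such an
origin {\bf adapted}. Then $[m]$ is multiplication by $m$ on this fiber. In
particular, $[m]$ is generically \'etale when $m$ is invertible in the field.

\begin{proposition}\label{saturation}
Let $Y$ be a smooth projective variety over $k$ with trivial canonical bundle,
and $\pi\colon Y\to B$ an abelian fibration of relative dimension $n$. Let
$x\in Y$ be an uncovered point. Then $x$ lies on an irreducible closed subvariety
$Z\subset\pi^{-1}(\pi(x))$ of dimension $n$, in which the uncovered points of
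$Y$ are dense.
\end{proposition}

\begin{proof}
We first show that the fiber through $x$, which may be singular, contains the
image of an abelian variety. Then we apply Lemma \ref{multiples} to that abelian
variety.

\medskip
{\bf Step 1: construction of $Z$.}
Put $V=k[[t]]$ and $K=k((t))$. Choose $\tilde x\in Y(V)$ with closed point $x$
and generic point over $B^\circ$. Let $A\subset Y_K$ be the fiber through this
generic point. Replacing $K$ by a finite extension, we may assume that $A$ has an
adapted origin and semistable reduction.

If the reduction is good, let $\cA$ be the abelian scheme over $V$ extending
$A$. Otherwise, after a further finite extension, $A$ has a regular projective
model $\cA$ given by Mumford's construction (\cite[Theorem 3.5]{Ku}). Each
component of its special fiber is birational to a bundle of positive-dimensional
tori over an abelian variety, and so is uniruled. In both cases, let
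$\psi\colon\cA\dto Y$ be the natural map and $\Gamma$ its normalized graph.

The special fiber of the closure of $A$ in $Y_V$ has pure dimension $n$. It
contains $x$ and lies in $\pi^{-1}(\pi(x))$. Let $Z$ be a component of it through
$x$. Some $n$-dimensional component $\tilde Z$ of the special fiber of $\Gamma$
maps onto $Z$. Since $x$ is uncovered, $Z$ is not uniruled, and hence neither is
$\tilde Z$. By Proposition \ref{abh}, $\tilde Z$ is not exceptional over $\cA$.
So it is birational to a component of the special fiber $A_0$ of $\cA$. It
follows that $\cA$ is an abelian scheme, and that $\psi$ restricts to a dominant
rational map $A_0\dto Z$.

Let $x_0\in A_0$ be the reduction of $\tilde x\in A(K)$. The pair $(x_0,x)$ lies
on the graph of $\psi$. By Proposition \ref{abh} again, $\psi$ is defined at
$x_0$, and $\psi(x_0)=x$.

\medskip
{\bf Step 2: density.}
Suppose that all points of a dense open set $Z^\circ\subset Z$ are covered in
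$Y$. The points of $A_0$ at which $\psi$ is defined and takes a value in
$Z^\circ$ form a dense open set. By Lemma \ref{multiples}, this set contains a
point $y_0$ with $my_0=x_0$ for some $m\equiv1\pmod{pd}$. Lift $y_0$ to
$\tilde y\in\cA(V)$. The pair $(\tilde y,m\tilde y)$ is a $K$-point of the graph
of $[m]\colon Y\dto Y$. It specializes in $Y\times Y$ to $(\psi(y_0),x)$. As
$\psi(y_0)$ is covered, Lemma \ref{transport} shows that $x$ is covered. This is
a contradiction.
\end{proof}

\begin{theorem}\label{criterion}
Let $Y$ be a smooth projective variety of dimension $2n$ over $k$ with trivial
canonical bundle. Let $\pi_i\colon Y\to B_i$, $i=1,2$, be transversal abelian
fibrations of relative dimension $n$. Suppose that $Y$ contains a uniruled prime
divisor $D$ whose intersection with a general fiber of $\pi_1$ has a generating
irreducible component. Then every point of $Y(k)$ is covered.
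\end{theorem}

\begin{proof}
Let $\Sigma$ be the Zariski closure of the set of uncovered points. Take a point
$x$ on a general fiber of $\pi_1$, and give this fiber an adapted origin. By
Lemma \ref{multiples}, $x=[m](y)$ with $y\in D$ and $m\equiv1\pmod{pd}$. Since
$y$ is covered, so is $x$, by Lemma \ref{transport}. Therefore $\Sigma\neq Y$.

Suppose that $\Sigma\neq\emptyset$. Proposition \ref{saturation} gives an
$n$-dimensional subvariety $Z$ of a fiber of $\pi_1$ in which the uncovered
points are dense. By transversality, $\pi_2\colon Z\to B_2$ is finite, hence
surjective. So for a dense set of $b\in B_2^\circ$ the fiber $\pi_2^{-1}(b)$
contains an uncovered point. These fibers are irreducible of dimension $n$. By
Proposition \ref{saturation}, applied to $\pi_2$, they are contained in $\Sigma$.
This gives $\Sigma=Y$, a contradiction.
\end{proof}

\section{Twists with two Lagrangian fibrations}

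In this section the ground field is $\C$. Let $X$ and $\pi\colon X\to B=\PP^n$
be as in Theorem \ref{double}. Denote by $q$ the integral
Beauville--Bogomolov--Fujiki form on $H^2(X,\Z)$, by $\Omega$ a holomorphic
symplectic form, and by $\sigma$ its class. Let $T=\NS(X)^\perp$ be the
transcendental lattice. Let $f$ be the primitive integral class on the ray of
$c_1(\pi^*\cO(1))$; it satisfies $q(f)=0$.

We use the following standard facts. A fibration of a hyperk\"ahler manifold
over a normal projective base of smaller positive dimension is Lagrangian, and
all components of all its fibers are Lagrangian (\cite{Mat1,Mat2}). The
restriction from the second rational cohomology of the manifold to that of a
smooth fiber has rank one (see \cite{Og}).

\subsection{Degenerate twistor deformations of finite order}

Let $\eta$ be the multiple of the Fubini--Study form for which $[\pi^*\eta]=f$.
Let $\mathfrak g=\pi_*T_{X/B}$ be the sheaf of vertical vector fields; $\Omega$
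identifies it with $\Omega^1_B$. Let $\cG=\exp(\mathfrak g)$ be the corresponding
sheaf of commutative groups of automorphisms of $X$ over $B$, in the analytic
topology. Its sections act on smooth fibers by translations. Regluing $X$ by a
cocycle with values in $\cG$ gives a {\bf Tate--Shafarevich twist} of $X$.

\begin{theorem}\label{twistor}
For every $t\in\C$, the form $\Omega+t\pi^*\eta$ is holomorphic symplectic for a
unique complex structure on the smooth manifold $X$. The resulting manifold
$X_t$ is hyperk\"ahler, and $\pi\colon X_t\to B$ is a Lagrangian fibration with
the same fibers as before. It is the Tate--Shafarevich twist of $X$ by the image
$\tau(t)\in H^1(B,\cG)$ of $t[\eta]\in H^1(B,\mathfrak g)$.
\end{theorem}

\begin{proof}
The complex structure and the fibration are constructed in \cite{Ve} and
\cite[Section 3]{BDV}. The K\"ahler property is proved in \cite{SV}. The last
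assertion is \cite[Theorem 1.2]{AR}.
\end{proof}

The kernel of the homomorphism $\tau$ is studied in \cite{AR}. We need only the
following part of its description.

\begin{claim}\label{kernel}
There is an integer $e\geq1$ such that $\tau(e\,q(\sigma,v))=0$ for all $v\in T$.
\end{claim}

\begin{proof}
Since $T$ is finitely generated, it suffices to show that each
$\tau(q(\sigma,v))$ has finite order. We may therefore replace $v$ by a multiple.

Let $F$ be any fiber, and $\tilde F$ the disjoint union of resolutions of its
components. By the theory of weights, the maps from $H^2(X,\Q)$ to $H^2(F,\Q)$
and to $H^2(\tilde F,\Q)$ have the same kernel. This kernel is a Hodge
substructure whose complexification contains $\sigma$, so it contains $T$. The
sheaf $R^2\pi_*\Z$ is constructible. Hence a multiple of $v$ vanishes in
$H^0(B,R^2\pi_*\Z)$, and defines a class in $H^1(B,R^1\pi_*\Z)$. Its image in
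$H^1(B,R^1\pi_*\cO_X)=H^2(X,\cO_X)$ is its $(0,2)$-component.

Fix an ample class $h$. Contraction with $h$ is an isomorphism
$\mathfrak g\to R^1\pi_*\cO_X$ (\cite{Mat3}; see also \cite{AR}). On a smooth
fiber it is the differential of the polarization isogeny. So a fixed multiple of
any local section of $R^1\pi_*\Z$ corresponds to a vector field whose exponential
is the identity on the smooth fibers, and hence everywhere. After multiplying
$v$ again, the class $t[\eta]\in H^1(B,\mathfrak g)$ corresponding to $v^{0,2}$
satisfies $\tau(t)=0$.

It remains to compute $t$. The image $\kappa\in H^1(X,T_X)$ of $[\eta]$ satisfies
$\kappa\cdot\sigma=f$, and contraction with $\kappa$ is skew with respect to $q$.
Therefore
\[
q(v,\sigma)=\pm t\,q(\kappa\cdot h,\sigma)=\mp t\,q(h,f).
\]
As $q(h,f)$ is an integer, $\tau(q(\sigma,v))=0$.
\end{proof}

\begin{lemma}\label{dominate}
Let $d$ be the degree of a multisection of $\pi$ as in \eqref{mult}. If
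$\ell\,\tau(t)=0$ for some $\ell$ prime to $d$, then there is a dominant
meromorphic map $X_t\dto X$.
\end{lemma}

\begin{proof}
Choose an open cover $\{U_i\}$ of $B$ on which $\tau(t)$ is given by a cocycle
$g_{ij}$ with $\ell g_{ij}=h_j-h_i$, where $h_i\in\cG(U_i)$. Thus $X_t$ is glued
from the charts $\pi^{-1}(U_i)$ by $y_i=y_j+g_{ij}$. Take a positive multiple $m$
of $\ell$ with $m\equiv1\pmod d$. Formula \eqref{mult} gives
$[m](y+g)=[m](y)+mg$ on general fibers. Hence the meromorphic maps
\[
y_i\longmapsto[m](y_i)+\frac m\ell\,h_i
\]
from the charts to $X$ agree on the overlaps. They are surjective on general
fibers.
\end{proof}

\subsection{The second fibration}\label{ss:double}

For a projective hyperk\"ahler manifold $Y$, let $W(Y)$ be the group generated by
the reflections in the classes of prime divisors of negative square. We identify
the second cohomology of birational hyperk\"ahler manifolds.

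\begin{theorem}\label{cones}
For each deformation class of hyperk\"ahler manifolds with $b_2\geq5$ there is a
constant $M$ with the following property. Let $Y$ be a projective member, and
$\alpha\in\NS(Y)$ a class in the positive cone. Suppose that $q(\alpha,z)\neq0$
for all $z\in\NS(Y)$ with $-M\leq q(z)<0$. Then, for some $w\in W(Y)$, the class
$w\alpha$ is ample on a birational hyperk\"ahler model of $Y$. Moreover, $W(Y)$
acts by integral Hodge isometries, and each of its orbits meets the closed
movable cone at most once.
\end{theorem}

\begin{proof}
The group $W(Y)$ is an integral reflection group, and the closed movable cone is
its fundamental chamber (\cite[Section 6]{Mar}). The ample cones of birational
models are the chambers cut out in this cone by the orthogonals of MBM classes
(\cite[Theorem 6.2]{AV1}). Primitive MBM classes have bounded square in a given
deformation class (\cite{AV2}).
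\end{proof}

\begin{theorem}\label{syz}
A line bundle on a hyperk\"ahler manifold whose first Chern class is non-zero,
nef and isotropic is semiample.
\end{theorem}

\begin{proof} \cite{OAI}. \end{proof}

Fix $M$ for the deformation class of $X$. We shall find a twist with a second
isotropic class $f'$ such that $f+f'$ satisfies the assumption of Theorem
\ref{cones}.

\begin{claim}\label{choiceg}
There is $g\in\NS(X)$ with $q(g)=0$ and $q(f,g)>0$, such that no $z\in\NS(X)$
with $-M\leq q(z)<0$ is orthogonal to both $f$ and $g$.
\end{claim}

\begin{proof}
Write $f^\perp\cap\NS(X)=\Z f\oplus\Lambda$. The lattice $\Lambda$ is negative
definite, so it has finitely many non-zero vectors of square at least $-M$.
Choose a homomorphism $\lambda\colon\Lambda\to\Q$ which takes a non-integral
value on each of them. There is $g\in\NS(X)_\Q$ with $q(g,f)=1$ and
$q(g,\cdot)|_\Lambda=\lambda$. Adding a multiple of $f$ makes $g$ isotropic. If
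$z=jf+z_0$ with $z_0\in\Lambda$ and $-M\leq q(z)<0$, then
$q(g,z)=j+\lambda(z_0)\neq0$. Finally, clear the denominators of $g$.
\end{proof}

\begin{proposition}\label{lattice}
There are $t\in\C$ and $f'\in\NS(X_t)$ such that:
\begin{enumerate}
\item $\ell\,\tau(t)=0$ for a prime $\ell$ not dividing $d$;
\item $q(f')=0$ and $q(f,f')>0$;
\item no $z\in\NS(X_t)$ with $-M\leq q(z)<0$ is orthogonal to $f+f'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $e$ and $g$ from Claims \ref{kernel} and \ref{choiceg}, and put $a=q(f,g)$.
The lattice $T$ is non-degenerate of rank at least two, so it is isotropic modulo
infinitely many primes. Choose such a prime $\ell>aM$ not dividing
$2de\operatorname{disc}(T)$. There is then $u\in eT$ with $u\notin\ell T$ and
$\ell\mid q(u)$. Put
\[
t=-\frac{q(\sigma,u)}{\ell},\qquad
f'=2\ell g+2au-a\,\frac{q(u)}{\ell}\,f.
\]
Claim \ref{kernel} gives the first property. The class $f'$ is integral. Since
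$u$ is orthogonal to $f$ and $g$, we have $q(f,f')=2a\ell$ and
$q(f')=4a^2q(u)-4a^2q(u)=0$.

The period of $X_t$ is $\sigma+tf$. Hence a class $z\in H^2(X,\Z)$ belongs to
$\NS(X_t)$ if and only if
\begin{equation}\label{ns}
z-\frac{q(z,f)}{\ell}\,u\in\NS(X)_\Q.
\end{equation}
In particular $f'\in\NS(X_t)$.

Let $z\in\NS(X_t)$. By \eqref{ns}, $\ell\,q(z,v)=q(z,f)\,q(u,v)$ for all
$v\in T$. As $q$ is non-degenerate on $T/\ell T$, we can choose $v$ with
$\ell\nmid q(u,v)$. This gives $\ell\mid q(z,f)$. Taking $v=u$ then gives
$\ell\mid q(z,u)$. It follows that $\ell\mid q(z,f')$.

Suppose now that $-M\leq q(z)<0$ and $q(z,f+f')=0$. Write
$q(z,f)=-q(z,f')=j\ell$ with $j\in\Z$. The orthogonal complement of the plane
$\langle f,f'\rangle$ in $H^{1,1}(X_t,\mathbb R)$ is negative definite.
Projecting $z$ to this plane, we get
\[
-M\leq q(z)\leq\frac{2\,q(z,f)\,q(z,f')}{q(f,f')}=-\frac{j^2\ell}{a}.
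\]
Since $\ell>aM$, this forces $j=0$. Then $z\in\NS(X)$ by \eqref{ns}, and
$0=q(z,f')=2\ell\,q(z,g)$. This contradicts the choice of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{double}]
Take $t$ and $f'$ from Proposition \ref{lattice}. The class $f+f'$ has positive
square, so $X_t$ is projective by Huybrechts' criterion (\cite{Hu}). The map
$X_t\dto X$ of Lemma \ref{dominate} is therefore rational.

The class $f$ is nef on $X_t$ and $q(f,f+f')>0$, so $f+f'$ lies in the positive
cone. By Theorem \ref{cones}, there are $w\in W(X_t)$ and a birational model $Y$
of $X_t$ on which $w(f+f')$ is ample.

We check that $wf$ and $wf'$ are nef on $Y$. Otherwise a wall of the ample cone
of $Y$ would cross the open segment between them. This would give
$z\in\NS(X_t)$ with $-M\leq q(z)<0$ and $q(z,f)\,q(z,f')<0$. Both factors are
divisible by $\ell$, by the proof of Proposition \ref{lattice}. Projecting to
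$\langle f,f'\rangle$ as there, we would get $q(z)\leq-\ell/a<-M$, which is
absurd.

Both $f$ and $wf$ lie in the closed movable cone, so $wf=f$. By Theorem
\ref{syz}, the classes $f$ and $wf'$ define Lagrangian fibrations $\pi_1$ and
$\pi_2$ on $Y$. The sum of these classes is ample, so no curve is contracted by
both, and the fibrations are transversal. Finally, $\pi_1$ and
$\pi\colon X_t\to B$ are given by the same linear system. Their general fibers
are birational abelian varieties, hence isomorphic.
\end{proof}

\subsection{A horizontal uniruled divisor}

\begin{proposition}\label{divisor}
Let $Y$ be a projective hyperk\"ahler manifold of dimension $2n$ with transversal
Lagrangian fibrations $\pi_i\colon Y\to B_i$. Then $Y$ contains a uniruled prime
divisor $D$ dominating $B_1$. Suppose moreover that the geometric generic fiber
$A$ of $\pi_1$ is not isogenous to a product of elliptic curves, and let $H$ be
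an ample class. Then $D\cap A$ has an irreducible component $D_1$ with
$D_1^2\cdot H^{n-2}>0$ on $A$.
\end{proposition}

\begin{proof}
Consider a map $[m]\colon Y\dto Y$ for the fibration $\pi_2$, with $m>1$. Let
$\Gamma$ be its normalized graph, and $E$ the exceptional locus of the first
projection. Let $Z\subset Y$ be the image of $E$ under the second projection. By
Proposition \ref{abh}, $Z$ is a union of rational curves. It does not dominate
$B_2$, since $[m]$ is a map over $B_2$ which is regular over $B_2^\circ$.

By Lemma \ref{transport}, the second projection $\Gamma\to Y$ is \'etale over
$Y\setminus Z$. It is also proper, so it gives a connected finite \'etale cover
of $Y\setminus Z$ of degree $m^{2n}>1$. Since $Y$ is simply connected, $Z$ has a
component $D$ of codimension one. This divisor is uniruled. The non-empty fibers
of $\pi_2|_D$ have dimension at least $n$ and are finite over $B_1$, so $D$
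dominates $B_1$.

The divisor $D\cap A$ is effective and non-zero. It is ample, because the
restriction of $H^2(Y,\Q)$ to a smooth fiber has rank one. Each of its components
$D_i$ is the pullback of an ample divisor from a quotient abelian variety $A_i$
of $A$. Ampleness of the sum implies that $A\to\prod A_i$ is finite. By
assumption, the $A_i$ are then not all elliptic curves. If $\dim A_1\geq2$, then
$D_1^2\cdot H^{n-2}>0$.
\end{proof}

\section{Reductions of hyperk\"ahler manifolds}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Y$, $\pi_1$, $\pi_2$ and $\phi\colon Y\dto X$ from Theorem \ref{double}.
The smooth fibers of $\pi$ which are isogenous to a product of elliptic curves
lie over a countable union of closed subsets of the smooth locus in $\PP^n$. By
$(*)$, these subsets are proper. So a very general fiber of $\pi_1$ is not of
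this kind, and neither is its geometric generic fiber. Take $D$ and $D_1$ from
Proposition \ref{divisor}. Over an \'etale cover of a dense open subset of $B_1$,
the component $D_1$ extends to a flat family of geometrically integral divisors
in the fibers, all contained in $D$.

All these data, and a dominant generically finite map $\PP^1\times D'\dto D$, are
defined over a finitely generated ring $R'$ with $R\subset R'\subset\C$. After
inverting a non-zero element of $R'$, the following hold at every geometric point
$s$ of $\Spec R'$:
\begin{enumerate}
\item $X_s$ and $Y_s$ are smooth projective varieties with trivial canonical
bundles, and $\phi_s\colon Y_s\dto X_s$ is generically \'etale;
\item $\pi_{1,s}$ and $\pi_{2,s}$ are transversal abelian fibrations of relative
dimension $n$;
\item $D_s$ is a uniruled prime divisor, and its intersection with a general
fiber of $\pi_{1,s}$ has a component $D_1$ with $D_1^2\cdot H^{n-2}>0$.
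\end{enumerate}
A prime divisor in an abelian variety which is not generating is a translate of
an abelian subvariety, and so has numerically trivial square. Hence the component
in the third item is generating.

Let $s$ be an $\overline\F_p$-point of $\Spec R'$. By Theorem \ref{criterion},
every point of $Y_s$ is covered. The graph of $\phi_s$ maps onto $X_s$, so every
point of $X_s$ is covered, by Lemma \ref{transport}. Finally, the image of
$\Spec R'\to\Spec R$ contains a dense open set $S$, and every
$\overline\F_p$-point of $S$ lifts to $\Spec R'$.
\end{proof}

The same proof applies to any projective hyperk\"ahler manifold birational to
$X$, since it is dominated by the same $Y$.

\begin{corollary}\label{families}
Let $S$ be a scheme of finite type over $\Z$, and $\cX\to S$ a smooth projective
morphism. Suppose that all its complex fibers satisfy the assumptions of Theorem
\ref{main}. Then, for all but finitely many $p$ and for all
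$s\in S(\overline\F_p)$, every point of $\cX_s(\overline\F_p)$ lies on a rational
curve.
\end{corollary}

\begin{proof}
We use Noetherian induction, and may assume that $S$ is integral. If $S$ does not
dominate $\Spec\Z$, it accounts for a single prime. Otherwise Theorem \ref{main}
gives the assertion over a dense open subset, and we pass to its complement.
\end{proof}

\subsection{Examples}\label{ss:examples}

\begin{proposition}\label{unipotent}
Let $\pi\colon X\to\PP^n$ be a Lagrangian fibration on a projective hyperk\"ahler
manifold, with $n\geq2$. Suppose that the local monodromy on the first cohomology
of the fibers is unipotent at the general point of each divisor in $\PP^n$. Then
$(*)$ holds.
\end{proposition}

\begin{proof}
Let $A$ be a very general fiber. The monodromy preserves $\NS(A)$ and acts on it
through a finite group. A unipotent element of finite order is trivial, and the
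local monodromies generate the monodromy group, as $\PP^n$ is simply connected.
So $\NS(A)$ is monodromy invariant. By the global invariant cycle theorem, it
lies in the image of $H^2(X,\Q)$, which has rank one. A variety isogenous to a
product of $n$ elliptic curves has Picard number at least $n$.
\end{proof}

By the Picard--Lefschetz formula, Proposition \ref{unipotent} applies to the
following fibrations. In each case $b_2\geq7$, so Theorem \ref{main} and
Corollary \ref{families} apply as well.
\begin{enumerate}
\item The Beauville--Mukai systems: smooth projective moduli spaces of stable
sheaves supported on the curves of a very ample linear system on a K3 surface.
They are of $K3^{[n]}$-type.
\item The Debarre systems: the Albanese fibers of the analogous moduli spaces for
a very ample linear system on an abelian surface (\cite{De,Yo}). They are of
generalized Kummer type.
\item The projective hyperk\"ahler compactifications of the intermediate Jacobian
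fibration of any smooth cubic fourfold (\cite{LSV,Sa}). They are of O'Grady's
ten-dimensional type.
\end{enumerate}
Condition $(*)$ depends only on the fibers. The same conclusions therefore hold
for all projective degenerate twistor deformations of these examples.

\end{document}
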